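\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lodd}{L^2_{\mathrm{odd}}}
\newcommand{\diff}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}

\title{Korn's inequality from the viewpoint of an obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of Cassese's dimension-free
estimates for Korn's inequality in $L^p$. The proof also removes the
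factor $\sqrt3$ from them: in every dimension $d\ge2$, the best constant
is $p^*-1$, both in Korn's inequality and in its trace-free version.
The upper bounds come from one $L^2$ isometry and one convex
minimisation, and the lower bounds from a supporting line of a convex
function of one variable. No probability and no Calder\'on--Zygmund
theory are used.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the best constants in Korn's inequality.
Let $d\ge2$ and $p\in(1,\infty)$, and put $p^*=\max(p,p')$ with
$p'=p/(p-1)$. The gradient of a map $u\colon\R^d\to\R^d$ splits
orthogonally in two natural ways,
$\nabla u=\cE(u)+\cA(u)=\cE_0(u)+\cA_0(u)$, where
\begin{align*}
\cE(u)&=\tfrac12(\nabla u+\nabla u^t),&
\cA(u)&=\tfrac12(\nabla u-\nabla u^t),\\
\cE_0(u)&=\cE(u)-\tfrac1d(\dv u)\,\Id,&
\cA_0(u)&=\cA(u)+\tfrac1d(\dv u)\,\Id.
\end{align*}
We write $C(p,d)$ and $C_0(p,d)$ for the least constants such that
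\begin{align}
\|\cA(u)\|_{L^p}&\le C(p,d)\,\|\cE(u)\|_{L^p},\label{eq:korn}\\
\|\cA_0(u)\|_{L^p}&\le C_0(p,d)\,\|\cE_0(u)\|_{L^p}\label{eq:korn0}
\end{align}
for all $u\in\dot W^{1,p}(\R^d,\R^d)$. Matrices carry the Frobenius norm.

The main theorem of Cassese \cite[Theorem 1.2]{Cassese} places $C(p,d)$,
and for $d\ge3$ also $C_0(p,d)$, between $p^*-1$ and $\sqrt3\,(p^*-1)$.
It further shows that \eqref{eq:korn} holds with constant $p^*-1$ for
\emph{generalised-radial} maps, those of the form $u(x)=r(|x|)x$ with
$r$ matrix-valued, and that this is optimal in that class when $d=2$ and
$p\ge2$. In the plane, \cite[Theorem 1.1]{Cassese} lowers the factor
$\sqrt3$ to $1.158$. The following theorem contains all of these
statements, and confirms the value of the two constants conjectured in
\cite{Cassese}.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $p\in(1,\infty)$. Every $u\in\dot W^{1,p}(\R^d,\R^d)$
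satisfies
\[
\|\cA(u)\|_{L^p}\le(p^*-1)\|\cE(u)\|_{L^p},\qquad
\|\cA_0(u)\|_{L^p}\le(p^*-1)\|\cE_0(u)\|_{L^p}.
\]
Both constants are optimal, that is,
\[
C(p,d)=C_0(p,d)=p^*-1.
\]
If $d=2$ and $p\ge2$, they remain optimal among generalised-radial maps.
\end{theorem}

In \cite{Cassese} each part of the result has its own machinery. The
general upper bound uses a stochastic representation of second-order
Riesz transforms and Burkholder's subordination theorem. The lower bound
for $p<2$ uses a correspondence between martingales and laminates. The
radial bound needs, in addition, a theorem of Ball and Sivaloganathan,
and the planar bound quotes an estimate for the Beurling--Ahlfors
transform. We need none of these. All the upper bounds follow from the
inequality
\begin{equation}\label{eq:key}
\int\min\bigl(|Sf|,\lambda-|f|\bigr)^2\le\int|f|^2\qquad(\lambda>0)
\end{equation}
for a certain isometry $S$ of $L^2$, by integration in $\lambda$. All the
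lower bounds follow from one convexity argument, apart from the last
sentence of the theorem, for which we give an example.

\begin{remark}[Earlier work]
The closest earlier work, besides \cite{Cassese}, is the recent proof of
the Iwaniec conjecture by Agazzi et al.\ \cite{Agazzi}, which followed
Guerra's result for symmetric matrices \cite{Guerra}. For $d=2$ the
trace-free inequality in Theorem~\ref{thm:main} is their norm bound for
the Beurling--Ahlfors transform, and $C(p,2)=p^*-1$ follows from that
bound by \cite[Section 5]{Cassese}. Inequality \eqref{eq:key} is an
analogue of their main theorem, and Lemma~\ref{lem:obstacle} below plays
the part of their projection lemma, with the same kind of dichotomy and
the same use of translations. They project a scalar function under a
gradient constraint and use the planar determinant.

We use instead a vector-valued form of the decomposition of Br\'ezis and
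Strauss \cite{BS}. Decompositions of this kind were applied to weak-type
bounds for Riesz transforms by Ouyang, Spector and Stockdale \cite{OSS}
and by Ba\~nuelos, Hormozi and Volberg \cite{BHV}. An extension of the
Iwaniec bound to differential forms is announced in \cite{Agazzi}, and
the introduction of \cite{BHV} names the Br\'ezis--Strauss decomposition
as a tool for it. Our Proposition~\ref{prop:S} is such a bound, for
$d$-tuples of one-forms; we prove it in full, but claim no priority for
it or for the method. The contribution of this paper is the lossless
reduction of both Korn inequalities to that bound, together with a
complete elementary proof. We are not aware of an earlier determination
of $C(p,d)$ or $C_0(p,d)$ for $d\ge3$ and $p\ne2$.
\end{remark}

\subsection{Preliminaries}
We write $M_d(\R)$ for the real $d\times d$ matrices, with inner product
$\langle A,B\rangle=\mathrm{Tr}(AB^t)$ and norm $|A|$. Our conventions
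are $(a\otimes b)_{ij}=a_ib_j$ and $(\nabla u)_{ij}=\partial_ju_i$.

The space $\dot W^{1,p}$ consists of the locally integrable maps with
gradient in $L^p$. For $u\in\dot W^{1,p}$, the gradient $\nabla u$ is an
$L^p$ limit of gradients of maps in $C_c^\infty$. Indeed, subtract from
$u$ its mean over $\{R<|x|<2R\}$, cut off across this annulus, apply
Poincar\'e's inequality there, let $R\to\infty$ and mollify.

Let $\T^d=\R^d/\Z^d$, and let $\Lodd$ be the space of
$f\in L^2(\T^d,M_d(\R))$ with $f(-x)=-f(x)$. The only purpose of oddness
is to make the Laplacian invertible: odd functions have mean zero, so by
Fourier series $(-\Delta)^{-1}$ is a bounded, positive, self-adjoint
operator on $\Lodd$ with values in $W^{2,2}$.

We shall use one standard property of Sobolev functions
\cite[Lemma 7.7]{GT}: if $v\in W^{1,1}_{\mathrm{loc}}$, then $\nabla v=0$
almost everywhere on $\{v=0\}$. Applying it to the entries of $w$ and
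then to their first derivatives gives
\begin{equation}\label{eq:level}
\nabla^2w=0\quad\text{a.e.\ on }\{w=0\},\qquad w\in W^{2,2}(\T^d,M_d(\R)).
\end{equation}

\section{The setup and a pointwise estimate}

Define an operator $S$ on $\Lodd$ by its action on Fourier coefficients:
\[
\widehat{Sf}(\xi)=\widehat f(\xi)\,(2n\otimes n-\Id),\qquad
n=\frac{\xi}{|\xi|},\quad\xi\in\Z^d\setminus\{0\}.
\]
The matrix $2n\otimes n-\Id$ is real, symmetric, orthogonal and even in
$\xi$. Hence $S$ is a self-adjoint isometry of $\Lodd$, and it preserves
smoothness. Moreover $S\Delta$ is a differential operator:
\begin{equation}\label{eq:local}
(S\Delta w)_{ij}=2\sum_k\partial_j\partial_kw_{ik}-\Delta w_{ij},
\qquad w\in\Lodd\cap W^{2,2}.
\end{equation}

The next proposition is a variant of \cite[Proposition 2.1]{Cassese},
which corresponds to the symbol $2n\otimes n$. Subtracting the identity
does not affect the skew part of the image of a symmetric matrix, and it
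turns the operator into an isometry.

\begin{proposition}\label{prop:pointwise}
If $u\in C^\infty(\T^d,\R^d)$ is even, then at every point
\[
|\cA(u)|\le|S\cE(u)|,\qquad|\cA_0(u)|\le|S\cE_0(u)|.
\]
\end{proposition}

\begin{proof}
The gradient of $u$ is odd, and its Fourier coefficients have the form
$v\otimes n$ with $v=v(\xi)\in\mathbb C^d$. Those of $\dv u$ are then
$v\cdot n$. The field $H=\nabla^2\Delta^{-1}\dv u$ is symmetric, has trace
$\dv u$, and has coefficients $(v\cdot n)\,n\otimes n$. From
\[
\tfrac12(v\otimes n+n\otimes v)(2n\otimes n-\Id)
=\tfrac12(v\otimes n-n\otimes v)+(v\cdot n)\,n\otimes n
\]
we get $S\cE(u)=\cA(u)+H$. Skew and symmetric matrices are orthogonal, so
the first inequality follows.

Next, $S\bigl((\dv u)\Id\bigr)=2H-(\dv u)\Id$, and therefore
\[
S\cE_0(u)=\cA(u)+\bigl(1-\tfrac2d\bigr)H+\tfrac1d(\dv u)\,\Id.
\]
This matrix has skew part $\cA(u)$ and trace $(2-\frac2d)\dv u$. As
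$2-\frac2d\ge1$,
\[
|S\cE_0(u)|^2\ge|\cA(u)|^2+\tfrac1d(\dv u)^2=|\cA_0(u)|^2.\qedhere
\]
\end{proof}

\section{The toolkit: an obstacle problem and Burkholder's function}

\subsection{The obstacle problem}
The following lemma truncates $f$ at height $\lambda$ in such a way that
neither $f$ nor $Sf$ is changed where the truncation stays below that
height.

\begin{lemma}\label{lem:obstacle}
For $f\in\Lodd$ and $\lambda>0$ there is $g\in\Lodd$ with
$|g|\le\lambda$ such that
\begin{enumerate}
\item[(i)] $g=f$ and $Sg=Sf$ almost everywhere on $\{|g|<\lambda\}$;
\item[(ii)] $\|g\|_{L^2}^2+\|f-g\|_{L^2}^2\le\|f\|_{L^2}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $K=\{g\in\Lodd:|g|\le\lambda\text{ a.e.}\}$ is closed, bounded
and convex. So the continuous convex functional
\[
g\longmapsto\int_{\T^d}\bigl\langle(-\Delta)^{-1}(f-g),f-g\bigr\rangle
\]
attains its minimum on $K$. Let $g$ be a minimiser, and put
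$w=(-\Delta)^{-1}(f-g)\in\Lodd\cap W^{2,2}$. Differentiating along the
segment from $g$ to any $h\in K$ gives
$\int\langle w,h\rangle\le\int\langle w,g\rangle$. Choose
$h=\lambda w/|w|$, with $h=0$ where $w=0$; this function is odd. Since
$|g|\le\lambda$, we obtain
\begin{equation}\label{eq:contact}
\langle w,g\rangle=\lambda|w|\quad\text{almost everywhere.}
\end{equation}
Thus $w=0$ almost everywhere on $\{|g|<\lambda\}$. By \eqref{eq:level}
and \eqref{eq:local}, both $f-g=-\Delta w$ and $S(f-g)=-S\Delta w$ vanish
almost everywhere on that set. This is (i).

For every $z\in\R^d$, \eqref{eq:contact} gives
$\int\langle g,w(\cdot+z)\rangle\le\lambda\int|w|=\int\langle g,w\rangle$.
Hence
\[
\int_{\T^d}\Bigl\langle g,
\frac{2w-w(\cdot+te_k)-w(\cdot-te_k)}{t^2}\Bigr\rangle\ge0.
\]
As $t\to0$ the quotient tends to $-\partial_k^2w$ in $L^2$. Summing over
$k$ yields $\int\langle g,f-g\rangle\ge0$, which is equivalent to (ii).
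\end{proof}

\subsection{Burkholder's function}
For $a,b\ge0$ and $\lambda>0$ put
\[
L_\lambda(a,b)=a^2-\min(b,\lambda-a)^2=
\begin{cases}
2a\lambda-\lambda^2&\text{if }\lambda<a+b,\\
a^2-b^2&\text{if }\lambda\ge a+b.
\end{cases}
\]
This function is due to Burkholder \cite{B89} and \v Sver\'ak
\cite{Sverak}. The next lemma combines an integral formula of Baernstein
and Montgomery-Smith \cite{BM} with an inequality of Burkholder
\cite{B88}. We include the verification of both.

\begin{lemma}\label{lem:scalar}
For $p\in(1,2)$ there is $c_p>0$ such that, for all $a,b\ge0$,
\[
\Bigl(\frac a{p-1}\Bigr)^p-b^p\ge
c_p\int_0^\infty L_\lambda(a,b)\,\lambda^{p-3}\diff\lambda.
\]
Moreover $\int_0^\infty|L_\lambda(a,b)|\lambda^{p-3}\diff\lambda$ is at
most a constant, depending only on $p$, times $(a+b)^p$.
\end{lemma}

\begin{proof}
Put $s=a+b$. The last claim follows from
$|L_\lambda(a,b)|\le2s\min(\lambda,s)$. Splitting the integral at
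$\lambda=s$, we find
\[
\int_0^\infty L_\lambda(a,b)\,\lambda^{p-3}\diff\lambda
=\frac{2as^{p-1}}{p-1}-\frac{s^p}p+\frac{(a-b)s^{p-1}}{2-p}
=\frac{2s^{p-1}}{p(2-p)}\Bigl(\frac a{p-1}-b\Bigr).
\]
Take $c_p=p^{3-p}(2-p)/2$. By homogeneity and continuity we may assume
$a=p-1$, and the inequality to be proved becomes
\begin{equation}\label{eq:burk}
1-b^p\ge p^{2-p}(p-1+b)^{p-1}(1-b).
\end{equation}
If $b\le1$, two applications of the AM--GM inequality with weights $2-p$
and $p-1$ give
\[
p^{2-p}(p-1+b)^{p-1}(1-b)\le\bigl(1+(p-1)b\bigr)(1-b)
=1-(2-p)b-(p-1)b^2\le1-b^p.
\]
If $b\ge1$, the concavity of $t^{p-1}$ and the assumption $p<2$ give
\[
b^p-1=p\int_1^bt^{p-1}\diff t
\le p(b-1)\Bigl(1+\frac{b-1}2\Bigr)^{p-1}
\le p(b-1)\Bigl(1+\frac{b-1}p\Bigr)^{p-1},
\]
which is again \eqref{eq:burk}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{The upper bounds}

\begin{proposition}\label{prop:S}
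Let $p\in(1,\infty)$ and $f\in\Lodd$, with $f$ smooth if $p>2$. Then
\[
\|Sf\|_{L^p}\le(p^*-1)\|f\|_{L^p}.
\]
\end{proposition}

\begin{proof}
We first prove \eqref{eq:key}. Fix $\lambda>0$, take $g$ from
Lemma~\ref{lem:obstacle}, and put $m=\min(|Sf|,\lambda-|f|)$. Almost
everywhere on $\{|g|<\lambda\}$, property (i) gives $0\le m\le|Sg|$. On
$\{|g|=\lambda\}$ we have $|m|\le\bigl|\lambda-|f|\bigr|\le|f-g|$. Since
$S$ is an isometry, (ii) now gives
\[
\int_{\T^d}m^2\le\int_{\T^d}\bigl(|Sg|^2+|f-g|^2\bigr)
=\int_{\T^d}\bigl(|g|^2+|f-g|^2\bigr)\le\int_{\T^d}|f|^2.
\]
Equivalently, $\int_{\T^d}L_\lambda(|f|,|Sf|)\ge0$ for every $\lambda>0$.

Let $p<2$, so that $f,Sf\in L^2\subset L^p$ and $p^*-1=1/(p-1)$. By
Lemma~\ref{lem:scalar} and Fubini's theorem,
\[
(p^*-1)^p\|f\|_{L^p}^p-\|Sf\|_{L^p}^p\ge
c_p\int_0^\infty\lambda^{p-3}\int_{\T^d}L_\lambda(|f|,|Sf|)
\diff x\diff\lambda\ge0.
\]
For $p=2$ there is nothing to prove. For $p>2$, apply the case of the
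exponent $p'<2$ to $h=|Sf|^{p-2}Sf\in\Lodd$:
\[
\|Sf\|_{L^p}^p=\int_{\T^d}\langle f,Sh\rangle
\le(p-1)\|f\|_{L^p}\|h\|_{L^{p'}}
=(p-1)\|f\|_{L^p}\|Sf\|_{L^p}^{p-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
By density, translation and dilation we may assume that $u$ is smooth
with compact support in $(0,\frac12)^d$. Let $\tilde u$ be the periodic
extension of $u(x)+u(-x)$ from $[-\frac12,\frac12]^d$. It is smooth and
even, so Propositions~\ref{prop:pointwise} and~\ref{prop:S} give
\[
\|\cA(\tilde u)\|_{L^p(\T^d)}\le\|S\cE(\tilde u)\|_{L^p(\T^d)}
\le(p^*-1)\|\cE(\tilde u)\|_{L^p(\T^d)},
\]
and likewise for $\cA_0$ and $\cE_0$. The two summands of $\tilde u$ have
disjoint supports. Hence the norms of $\cA(\tilde u)$, $\cE(\tilde u)$,
$\cA_0(\tilde u)$ and $\cE_0(\tilde u)$ are $2^{1/p}$ times the
corresponding norms for $u$ on $\R^d$, and both inequalities follow.
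\end{proof}

\subsection{Lower bounds}
We treat both inequalities, and all $p$ and $d$, at once. The first half
of the argument is the classical lamination proof that a quasiconvex
envelope is rank-one convex (see \cite{Dacorogna}), in the special case
that we need. The second half is a supporting-line argument in the
tradition of Burkholder \cite{B88}; a similar one is used for the
Beurling--Ahlfors transform in \cite[Section 8]{DP}.

\begin{proposition}\label{prop:lower}
If \eqref{eq:korn} or \eqref{eq:korn0} holds with a constant $C$, then
$C\ge p^*-1$.
\end{proposition}

\begin{proof}
Let $P$ be the orthogonal projection of $M_d(\R)$ onto the symmetric
matrices in the first case, and onto the trace-free symmetric matrices in
the second. Put $F(M)=C^p|PM|^p-|M-PM|^p$ and
$M_{a,b}=a\,e_1\otimes e_2+b\,e_2\otimes e_1$. With $Q=(0,1)^d$, define
\[
\Phi(a,b)=\inf\Bigl\{\int_QF(M_{a,b}+\nabla\varphi):
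\varphi\in W_0^{1,\infty}(Q,\R^d)\Bigr\}.
\]
Then $\Phi(ta,tb)=t^p\Phi(a,b)$ for $t>0$, and $\Phi(0,0)=0$ by
hypothesis. Since $M_{a,b}$ is trace-free, the choice $\varphi=0$ gives in
both cases
\begin{equation}\label{eq:majorant}
\Phi(a,b)\le F(M_{a,b})=2^{-p/2}\bigl(C^p|a+b|^p-|a-b|^p\bigr).
\end{equation}

\emph{Step 1: $\Phi$ is finite and convex in each variable.}
Let $a=\theta a_1+(1-\theta)a_2$ with $\theta\in(0,1)$, and fix
$\varphi_1,\varphi_2\in W_0^{1,\infty}(Q,\R^d)$. Let $\sigma$ be a
$1$-periodic Lipschitz function with slope $a_1-a$ on $(0,\theta)$ and
$a_2-a$ on $(\theta,1)$. The maps
\[
\psi_N(x)=\min\bigl(1,N\operatorname{dist}(x,\partial Q)\bigr)\,
N^{-1}\sigma(Nx_2)\,e_1
\]
vanish on $\partial Q$ and have gradients bounded uniformly in $N$. The
matrix $M_{a,b}+\nabla\psi_N$ equals $M_{a_1,b}$ and $M_{a_2,b}$ on open
sets of measure $\theta+O(1/N)$ and $1-\theta+O(1/N)$ respectively. Fill
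the $i$th set, up to measure $1/N$, with finitely many disjoint cubes
$x_0+rQ$, and on each of them add $r\varphi_i((x-x_0)/r)$ to $\psi_N$.
Testing with the resulting map and letting $N\to\infty$ gives
\[
\Phi(a,b)\le\theta\int_QF(M_{a_1,b}+\nabla\varphi_1)
+(1-\theta)\int_QF(M_{a_2,b}+\nabla\varphi_2).
\]
Taking infima proves convexity in $a$. Exchanging the first two
coordinates proves convexity in $b$. In particular
$0=4\Phi(0,0)\le\sum\Phi(\pm a,\pm b)$, the sum being over the four
choices of signs. With \eqref{eq:majorant}, this excludes the value
$-\infty$.

\emph{Step 2: a supporting line.}
Fix $\varepsilon\in\{-1,1\}$ and put
$\gamma(t)=\Phi(1,\varepsilon t)+\Phi(t,\varepsilon)$. This function is
convex on $\R$, and homogeneity gives $\gamma(t)=t^p\gamma(1/t)$ for
$t>0$. Differentiating from the right at $t=1$, we get
$\gamma'_+(1)+\gamma'_-(1)=p\gamma(1)$. So $\frac p2\gamma(1)$ lies between
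the two one-sided derivatives, and
\[
\gamma(t)\ge\gamma(1)\Bigl(1+\frac p2(t-1)\Bigr)\qquad\text{for all }t\in\R.
\]
The right-hand side vanishes at $t_0=1-2/p$. Thus $\gamma(t_0)\ge0$, and
\eqref{eq:majorant} yields
$C|1+\varepsilon t_0|\ge|1-\varepsilon t_0|$. For $\varepsilon=1$ this says
$C\ge1/(p-1)$, and for $\varepsilon=-1$ it says $C\ge p-1$.
\end{proof}

It remains to prove the last sentence of Theorem~\ref{thm:main}. As in
\cite{Cassese} we use rotational fields, but with a power profile.

\begin{proposition}
For $d=2$ and $p\ge2$, neither \eqref{eq:korn} nor \eqref{eq:korn0} holds
for all generalised-radial maps with a constant smaller than $p-1$.
\end{proposition}

\begin{proof}
Let $J$ be the rotation by $\pi/2$. For $0<\alpha<2/p$ put
$\rho(r)=(r^{-\alpha}-1)_+$ and $u(x)=\rho(|x|)Jx$. This map is
generalised-radial, belongs to $W^{1,p}$ and vanishes outside the unit
disc $B$. With $r=|x|$ and $\omega=x/r$ we have
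\[
\nabla u=\rho J+r\rho'\,J\omega\otimes\omega,\qquad
J=J\omega\otimes\omega-\omega\otimes J\omega.
\]
Hence $\dv u=0$, so that $\cE_0(u)=\cE(u)$ and $\cA_0(u)=\cA(u)$. On $B$,
\[
\sqrt2\,|\cE(u)|=|r\rho'|=\alpha r^{-\alpha},\qquad
\sqrt2\,|\cA(u)|=|2\rho+r\rho'|=|(2-\alpha)r^{-\alpha}-2|.
\]
As $\alpha\uparrow2/p$ we have $\|r^{-\alpha}\|_{L^p(B)}\to\infty$, and so
$\|\cA(u)\|_{L^p}/\|\cE(u)\|_{L^p}$ tends to $(2-2/p)/(2/p)=p-1$.
\end{proof}

The proof of Theorem~\ref{thm:main} is complete.

\section{Concluding remarks}

\subsection{The full gradient}
For $p\ge2$, Theorem~\ref{thm:main} and the triangle inequality in
$L^{p/2}$ give
\[
\|\nabla u\|_{L^p}^2\le\|\cE(u)\|_{L^p}^2+\|\cA(u)\|_{L^p}^2
\le\bigl(1+(p-1)^2\bigr)\|\cE(u)\|_{L^p}^2.
\]
This matches the lower bound in \cite[Section 4.3]{Cassese}, so the
constant is optimal.

\subsection{Other function spaces}
We have not treated the Orlicz and weighted inequalities that are given
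as applications in \cite{Cassese}. The weighted one rests on a weighted
martingale theorem, and we do not know how to obtain it from
Lemma~\ref{lem:obstacle}.

\begin{thebibliography}{99}

\bibitem{Agazzi}
A.~Agazzi, K.~Astala, R.~Ba\~nuelos, G.~Bruno, G.~Cassese, D.~Faraco,
A.~Guerra, M.~Hormozi, B.~Kirchheim, A.~Koski, V.~Kova\v c, J.~Kristensen,
F.~Pasqualotto, I.~Prause, E.~Saksman, V.~\v Sver\'ak, L.~Sz\'ekelyhidi,
R.~Tione, A.~Volberg and H.~Yang,
\emph{Sharp higher integrability theory, Part I: The $L^p$-norm of the
Beurling--Ahlfors transform}, arXiv:2609.28311 (2026).

\bibitem{BM}
A.~Baernstein II and S.~J.~Montgomery-Smith,
\emph{Some conjectures about integral means of $\partial f$ and
$\bar\partial f$}, in: Complex Analysis and Differential Equations
(Uppsala, 1997), Uppsala Univ., 1999, 92--109.

\bibitem{BHV}
R.~Ba\~nuelos, M.~Hormozi and A.~Volberg,
\emph{The Br\'ezis--Strauss decomposition and its applications},
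arXiv:2612.06870 (2026).

\bibitem{BS}
H.~Br\'ezis and W.~A.~Strauss,
\emph{Semi-linear second-order elliptic equations in $L^1$},
J. Math. Soc. Japan \textbf{25} (1973), 565--590.

\bibitem{B88}
D.~L.~Burkholder,
\emph{Sharp inequalities for martingales and stochastic integrals},
Ast\'erisque \textbf{157--158} (1988), 75--94.

\bibitem{B89}
D.~L.~Burkholder,
\emph{Differential subordination of harmonic functions and martingales},
in: Harmonic Analysis and Partial Differential Equations (El Escorial,
1987), Lecture Notes in Math. 1384, Springer, 1989, 1--23.

\bibitem{Cassese}
G.~Cassese,
\emph{Korn's inequality from the viewpoint of calculus of variations},
arXiv:2603.22431 (2026).

\bibitem{Dacorogna}
B.~Dacorogna,
\emph{Direct Methods in the Calculus of Variations}, 2nd ed., Springer,
2008.

\bibitem{DP}
K.~Domelevo and S.~Petermichl,
\emph{The Bellman function of the Beurling--Ahlfors transform},
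arXiv:2612.35448 (2026).

\bibitem{GT}
D.~Gilbarg and N.~S.~Trudinger,
\emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed.,
Springer, 1983.

\bibitem{Guerra}
A.~Guerra,
\emph{Quasiconvexity of the Burkholder function on symmetric matrices},
arXiv:2608.23388 (2026).

\bibitem{OSS}
Y.~Ouyang, D.~Spector and C.~B.~Stockdale,
\emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz
transform on $\R^n$}, arXiv:2608.18068 (2026).

\bibitem{Sverak}
V.~\v Sver\'ak,
\emph{Examples of rank-one convex functions},
Proc. Roy. Soc. Edinburgh Sect. A \textbf{114} (1990), 237--242.

\end{thebibliography}
\end{document}
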